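\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}[section]
  \newtheorem*{mainthm}{Main Theorem}
  \newtheorem{proposition}[theorem]{Proposition}
  \newtheorem{lemma}[theorem]{Lemma}
  \newtheorem{definition}[theorem]{Definition}
  \newtheorem{claim}{Claim}
\theoremstyle{remark}
  \newtheorem*{remark}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\stsubsection}[1]{\subsection*{\normalfont\scshape #1}}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\cP{\mathcal{P}}
\newcommand\bq{\mathbf{q}}
\newcommand\eps{\varepsilon}
\newcommand\vol{\operatorname{vol}}
\newcommand\lcm{\operatorname{lcm}}

\begin{document}
\title[Divisor correlations without nilsequences]
{Correlations of the divisor function\\ without nilsequences}
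\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\tau$ be the divisor function. Using the nilpotent Hardy--Littlewood
method, Matthiesen determined the asymptotic behaviour of
$$\sum_{n \in K \cap \Z^d} \prod_{i=1}^t \tau(\psi_i(n))$$
for convex $K \subseteq [-N,N]^d$ and affine-linear forms $\psi_i$ with
pairwise independent linear parts. We give a short elementary proof of her
theorem. It needs no pseudorandom majorant, no transference principle, no
nilsequences and no inverse theorem for the higher Gowers norms. It also
yields the lower order terms, with an error that saves a power of $N$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A recurring problem in multiplicative number theory is to decide how far
the values of an arithmetic function at linearly related points are
independent. For the divisor function $\tau$ it leads to the sums
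\begin{equation}\label{correlation}
 \sum_{n \in K \cap \Z^d} \tau(\psi_1(n)) \cdots \tau(\psi_t(n)),
\end{equation}
in which $K$ is convex and the $\psi_i$ are affine-linear forms.
Matthiesen \cite{matthiesen} proved that \eqref{correlation} obeys a
local-global principle as soon as no two of the forms have proportional
linear parts.

Her proof follows the method that Green and Tao \cite{gt-linear} developed
for the primes. She constructs a pseudorandom majorant for a $W$-tricked
divisor function, so that the inverse theorem of Green, Tao and Ziegler
\cite{gtz} can be transferred to it. Correlation with nilsequences is then
excluded by the equidistribution theory of \cite{gt-mobius,gt-orbits}.
A majorant, the inverse theorem and nilsequences are also the basis of her
extension to more general multiplicative functions \cite{matthiesen-mult},
and of the work of Matom\"aki, Shao, Tao and Ter\"av\"ainen \cite{mstt} on
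divisor functions in short intervals. The quasipolynomial inverse theorem
of Leng, Sah and Sawhney \cite{lss}, together with Leng's equidistribution
theorem \cite{leng}, now makes it possible to avoid majorants in problems
of this kind; see \cite{teravainen} for the primes. The whole difficulty
then rests on those two long papers.

We shall see that for the divisor function none of this theory is needed.
The point is that $\tau$ is built from \emph{Type I sums}
$f(n)=\sum_{k \leq D} \lambda_k 1_{k|n}$. For such functions we show
directly that uniformity of one degree implies uniformity of the next,
with polynomial losses. Everything thereby reduces to a bound for a linear
exponential sum. That bound saves a power of $N$, which absorbs the large
values of $\tau$ and makes a majorant superfluous.

\stsubsection{Notation and statement of the results}
We write $[N]=\{1,\dots,N\}$ and $e(x)=e^{2\pi i x}$. The symbol $\E$
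denotes an average, and $\|x\|$ is the distance from $x$ to $\Z$.
Throughout, $N \geq 2$ is an integer.

\begin{definition}[Finite complexity]
Let $\Psi=(\psi_1,\dots,\psi_t):\Z^d \to \Z^t$, where each
$\psi_i=\dot\psi_i+\psi_i(0)$ is an integral linear form plus an integer.
We say that $\Psi$ has \emph{finite complexity} if the $\dot\psi_i$ are
non-zero and pairwise linearly independent, and that it has \emph{size at
most $L$} if the coefficients of the $\dot\psi_i$ lie in $[-L,L]$.
\end{definition}

Given positive integers $\bq=(q_1,\dots,q_t)$, put
$$\alpha(\bq) := \E_{n \in (\Z/\lcm(\bq)\Z)^d}
  \prod_{i=1}^t 1_{q_i | \psi_i(n)},$$
and for a prime $p$ put
$$\beta_p := (1-p^{-1})^t \sum_{a_1,\dots,a_t \geq 0}
  \alpha(p^{a_1},\dots,p^{a_t}).$$
Let $\tilde\tau := \tau/\log N$. The following is the Main Theorem of
\cite{matthiesen}, where the error term is $o_{d,t,L}(N^d)$.

\begin{mainthm}
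Suppose that $\Psi:\Z^d \to \Z^t$ has finite complexity and size at most
$L$, and that $K \subseteq [-N,N]^d$ is convex with
$\Psi(K) \subseteq [1,N]^t$. Then
$$\sum_{n \in K \cap \Z^d} \prod_{i=1}^t \tilde\tau(\psi_i(n))
 = \vol(K) \prod_p \beta_p + O_{d,t,L}\Big(\frac{N^d}{\log N}\Big).$$
\end{mainthm}

Our route passes through a more precise formula. Let
$c_q(n)=\sum_{a \in (\Z/q\Z)^*} e(an/q)$ be Ramanujan's sum
\cite{ramanujan}, let $\tilde c_q := c_q/q$, and define
$$A(\bq) := \E_{n \in (\Z/\lcm(\bq)\Z)^d}
  \prod_{i=1}^t \tilde c_{q_i}(\psi_i(n)),
  \qquad \ell_q(y) := \log (y/q^2) + 2\gamma,$$
where $\gamma$ is Euler's constant.

\begin{theorem}[Power saving]\label{power-saving}
There is $\delta=\delta(t)>0$ such that, for $\Psi$ and $K$ as in the Main
Theorem,
$$\sum_{n \in K \cap \Z^d} \prod_{i=1}^t \tau(\psi_i(n))
 = \sum_{q_1,\dots,q_t \geq 1} A(\bq)
   \int_K \prod_{i=1}^t \ell_{q_i}(\psi_i(x))\,dx
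   + O_{d,t,L}(N^{d-\delta}).$$
The series converges absolutely.
\end{theorem}

For three binary linear forms a power saving is due to Browning
\cite[Thm 3]{browning}. We know of no earlier one for general systems.
Our exponent $\delta$ is effective but very small.

The proof borrows several ideas. \emph{Degree lowering} was introduced by
Peluse \cite{peluse} and carried over to the integers by Peluse and
Prendiville \cite{pp}; Grimmelt and Ter\"av\"ainen \cite{grimmelt} have
recently applied it to linear patterns with random coefficients. From
\cite{pp} we take the plan of forcing the frequencies of the difference
functions onto major arcs. Claim \ref{interchange} below is a variant of
the dual--difference interchange of that paper, and has a forerunner in
Gowers's work \cite{gowers}. The insertion of a small prime factor in
Claim \ref{dilation} goes back to Daboussi \cite{daboussi} and K\'atai
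\cite{katai}. Frantzikinakis and Host \cite{fh} combined it with the
inverse theorem to study Gowers norms of multiplicative functions. The
comparison of $\tau$ with a short divisor sum appears in \cite{mstt}.
What seems to be new is the way in which dilation by primes produces major
arcs, in Claim \ref{reciprocals}.

None of the results of these papers is used. Apart from the
Cauchy--Schwarz inequality and basic Fourier analysis, we assume only the
following classical facts.
\begin{enumerate}
\item The divisor bound $\tau(n) \leq n^{o(1)}$.
\item Chebyshev's estimate: for $P \geq 2$ there are $\gg P/\log P$ primes
in $(P,2P]$.
\item A convex subset $K$ of a cube of side $B \geq 1$ in $\R^d$ contains
$\vol(K)+O_d(B^{d-1})$ lattice points (see \cite[App.~A]{gt-linear}).
\item The sum $c_q(n)$ is multiplicative in $q$, and
\begin{equation}\label{ramanujan}
 1_{k|n} = \frac1k \sum_{q|k} c_q(n), \qquad
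 c_q(n) = \sum_{k|q} \mu(q/k)\, k\, 1_{k|n}.
\end{equation}
\end{enumerate}

\section{Local densities}

The two lemmas of this section will be used twice: for the main term, and
for the insertion of a prime in Section \ref{lowering-section}. In both,
$\Psi$ has finite complexity and size at most $L$. Note that
$|\tilde c_q| \leq 1$.

\begin{lemma}[Lattice point count]\label{lattice}
For every convex $K \subseteq [-N,N]^d$,
$$\sum_{n \in K \cap \Z^d} \prod_{i=1}^t \tilde c_{q_i}(\psi_i(n))
 = A(\bq)\vol(K) + O_d(N^{d-1}\lcm(\bq)).$$
\end{lemma}

\begin{proof}
Let $Q=\lcm(\bq)$. The assertion is trivial if $Q>N$. Otherwise each of
the $Q^d$ cosets of $Q\Z^d$ meets $K$ in
$Q^{-d}\vol(K)+O_d((N/Q)^{d-1})$ points, and the summand is constant on
cosets.
\end{proof}

\begin{lemma}[Singular series]\label{series}
We have
$$\sum_{\bq} |A(\bq)| \lcm(\bq)^{1/2} \ll_{t,L} 1
 \qquad\text{and}\qquad \sum_{\bq} A(\bq) = \prod_p \beta_p.$$
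\end{lemma}

\begin{proof}
By the Chinese remainder theorem $A$ is multiplicative, so we consider
$\bq=(p^{a_1},\dots,p^{a_t})$ with $a:=\max_i a_i \geq 1$. For $b \geq 1$,
\eqref{ramanujan} gives
\begin{equation}\label{prime-power}
 \tilde c_{p^b}(x) = 1_{p^b|x} - p^{-1}1_{p^{b-1}|x}.
\end{equation}
This function has mean zero, and its modulus has mean at most $2p^{-b}$.
Each $\psi_i$ takes any given value modulo $p^a$ with frequency at most
$Lp^{-a}$. Hence
\begin{equation}\label{crude}
 \alpha(\bq) \leq Lp^{-a}, \qquad |A(\bq)| \leq 2Lp^{-a}.
\end{equation}
Any two of the $\dot\psi_i$ have a non-zero $2\times2$ minor of modulus at
most $2L^2$. If $p>2L^2$, then each form, and each pair of forms, is
therefore uniformly distributed modulo $p^a$. In that case $A(\bq)=0$ if
exactly one $a_i$ is non-zero, and $|A(\bq)| \leq 4p^{-a-1}$ otherwise.

At most $(a+1)^t$ tuples of exponents have maximum $a$. So every Euler
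factor of the first series is $O_{t,L}(1)$, and those with $p>2L^2$ are
$1+O_t(p^{-3/2})$. This proves the first assertion.

For the second, substitute \eqref{prime-power} into
$\sum_{a_1,\dots,a_t \geq 0}A(p^{a_1},\dots,p^{a_t})$ and rearrange, as
\eqref{crude} permits. Each $\alpha(p^{a_1},\dots,p^{a_t})$ receives the
coefficient $(1-p^{-1})^t$, so the sum is $\beta_p$.
\end{proof}

\section{Two Cauchy--Schwarz lemmas and a reduction}
\label{reduction-section}

In this section we reduce both theorems to a statement about the
uniformity of Ramanujan sums with large moduli. Implied constants may
depend on $d$, $t$ and $L$.

For a function $G$ on an abelian group let
$\Delta_vG(x):=G(x)\overline{G(x+v)}$. If $g:\Z \to \C$ and $h \in \Z^s$,
we abbreviate
$$\Delta_h g(n) := \Delta_{h_1}\cdots\Delta_{h_s}g(n)
 = \prod_{\omega \in \{0,1\}^s} \mathcal C^{|\omega|}g(n+\omega\cdot h),$$
where $\mathcal C$ is complex conjugation and $|\omega|=\sum_j\omega_j$.
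We write $\widehat g(\theta):=\sum_n g(n)e(\theta n)$ when $g$ has finite
support. For a positive integer $M$ we set $f_{[M]}:=f1_{[M]}$ and
$I_M:=(-M,M)\cap\Z$.

\begin{definition}[Uniformity]
For integers $s \geq 0$ and $M \geq 1$ let
$$U_s(f;M) := M^{-s-1} \sum_{h \in \Z^s}
  \sup_\theta \big|\widehat{\Delta_h f_{[M]}}(\theta)\big|.$$
\end{definition}

This is a convenient substitute for the Gowers norm of order $s+2$. Only
$h \in I_M^s$ contribute to it, it is homogeneous of degree $2^s$ in $f$,
and it does not change when $f(n)$ is multiplied by $e(\theta n)$. The
next lemma is a standard iteration of van der Corput's inequality.

\begin{lemma}[Removing invariant factors]\label{cs}
Let $v_1,\dots,v_s \in \Z^l$, and let $u_1,\dots,u_s:\Z^l \to \C$ satisfy
$|u_j| \leq 1$ and $u_j(x+v_j)=u_j(x)$. Let $G:\Z^l \to \C$ have finite
support, let $H$ be a positive integer, and let $X$ be a finite non-empty
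set that contains $x-mv_j$ whenever $G(x)\neq0$, $m \in [H]$ and
$j \in [s]$. Then
$$\Big|\frac1{|X|}\sum_x G(x)\prod_{j=1}^s u_j(x)\Big|^{2^s}
 \ll_s H^{-s}\sum_{m \in I_H^s}
 \Big|\frac1{|X|}\sum_x \Delta_{m_1v_1}\cdots\Delta_{m_sv_s}G(x)\Big|.$$
\end{lemma}

\begin{proof}
The case $s=0$ is trivial. For $s \geq 1$ put $G'=Gu_1\cdots u_{s-1}$, so
that
$$\sum_x G'(x)u_s(x) = \sum_{x \in X}u_s(x)\,\E_{m \in [H]}G'(x+mv_s).$$
Apply the Cauchy--Schwarz inequality, extend the sum to all $x$ and expand
the square. This gives
$$\Big|\frac1{|X|}\sum_x G'(x)u_s(x)\Big|^2
 \leq \frac1H\sum_{m \in I_H}
 \Big|\frac1{|X|}\sum_x \Delta_{mv_s}G'(x)\Big|.$$
Now raise both sides to the power $2^{s-1}$, use H\"older's inequality,
and apply the case $s-1$ to $\Delta_{mv_s}G$ and the functions
$\Delta_{mv_s}u_j$, $j<s$.
\end{proof}

Its first application is a quantitative form, for bounded functions, of
the generalised von Neumann theorem of \cite{gt-linear}. We shall use that
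any finite arithmetic progression $J \subset \Z$ satisfies
\begin{equation}\label{L1}
 \int_0^1 |\widehat{1_J}(\theta)|\,d\theta \ll \log(2+|J|),
\end{equation}
as one sees by summing the geometric series.

\begin{lemma}[Generalised von Neumann inequality]\label{neumann}
Let $\Psi$ and $K$ be as in the Main Theorem, and let
$f_1,\dots,f_t:[N]\to\C$ be bounded by $1$. Then for each $i \in [t]$
$$\Big|N^{-d}\sum_{n \in K\cap\Z^d}\prod_{j=1}^t f_j(\psi_j(n))
  \Big|^{2^{t-1}} \ll U_{t-1}(f_i;N)\log N.$$
\end{lemma}

\begin{proof}
Extend the $f_j$ by zero, suppose that $i=t$, and put $s=t-1$. For each
$j \in [s]$ choose $v_j \in \Z^d$ of length $O(1)$ with
$\dot\psi_j(v_j)=0$ and $a_j:=\dot\psi_t(v_j)\neq0$. Apply Lemma \ref{cs}
with $u_j=f_j\circ\psi_j$, $G=1_K\cdot(f_t\circ\psi_t)$, $H=N$ and $X$ a
cube of side $\asymp N$. The left hand side above is then
$$\ll N^{-s-d}\sum_{m \in \Z^s}\Big|\sum_{n \in K_m\cap\Z^d}
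  g_m(\psi_t(n))\Big|,
  \qquad g_m:=\Delta_{(a_1m_1,\dots,a_sm_s)}f_t.$$
Here $K_m \subseteq K$ is an intersection of translates of $K$, and so is
convex. Choose a coordinate on which $\psi_t$ depends, and fix the others
in one of $O(N^{d-1})$ ways. What remains of the inner sum is a sum of
$g_m$ over a progression of length $O(N)$. By Parseval's identity and
\eqref{L1} it is $O(\sup|\widehat{g_m}|\log N)$. Since
$m \mapsto (a_1m_1,\dots,a_sm_s)$ is injective, the lemma follows.
\end{proof}

The following proposition will be proved in Section \ref{final-section}.

\begin{proposition}[Large moduli are uniform]\label{tail}
Let $s \geq 0$ and $0<\eta<1/2$. There is $\delta=\delta(s,\eta)>0$ such
that every function
$$f=\sum_{N^\eta<q\leq\sqrt N} b_q\tilde c_q, \qquad |b_q|\leq1,$$
satisfies $U_s(f;N)\ll_{s,\eta}N^{-\delta}$.
\end{proposition}

Such functions are Type I sums. Indeed, by \eqref{ramanujan},
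\begin{equation}\label{typeI}
 \sum_{q\leq\sqrt N} b_q\tilde c_q(n)
 =\sum_{k\leq\sqrt N}\lambda_k1_{k|n},
 \qquad
 \lambda_k=\sum_{j\leq\sqrt N/k}\frac{\mu(j)b_{jk}}j
 \ll \max_q|b_q|\log N.
\end{equation}
In particular, the divisor bound shows that this sum is at most
$N^{o(1)}\max_q|b_q|$ in modulus for $n\in[N]$.

\begin{proof}[Proof of Theorem \ref{power-saving} from Proposition
\ref{tail}]
Let $R=N^{1/(8t)}$, and let $1_\square$ be the indicator function of the
squares. Pairing the divisors $k$ and $n/k$, and using \eqref{ramanujan},
we obtain
$$\tau(n)+1_\square(n)=2\sum_{k\leq\sqrt n}1_{k|n}
 =2\sum_{q\leq\sqrt N}\tilde c_q(n)\sum_{j\leq\sqrt n/q}\frac1j
 \qquad(n\in[N]).$$
For $q\leq R$ we insert $\sum_{j\leq x}1/j=\log x+\gamma+O(1/x)$, valid
for all $x>0$. Thus $\tau=\tau^\sharp+\tau^\flat+\mathcal E$ on $[N]$,
where
$$\tau^\sharp(n):=\sum_{q\leq R}\tilde c_q(n)\ell_q(n),\qquad
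 \tau^\flat(n):=2\sum_{R<q\leq\sqrt N}\tilde c_q(n)
 \sum_{j\leq\sqrt n/q}\frac1j,$$
and $\sum_{n\leq N}|\mathcal E(n)|\ll R^2\sqrt N\leq N^{3/4}$.

Let $J=\{0,\dots,N-1\}$. The condition $j\leq\sqrt n/q$ says that
$n-q^2j^2\in J$, so Fourier inversion gives
\begin{equation}\label{separation}
 \tau^\flat(n)=\int_0^1\widehat{1_J}(-\theta)\,e(\theta n)f_\theta(n)
 \,d\theta,
\end{equation}
where
$$f_\theta:=\sum_{R<q\leq\sqrt N}b_q(\theta)\tilde c_q,\qquad
 b_q(\theta):=2\sum_{j\leq\sqrt N/q}\frac{e(-\theta q^2j^2)}j\ll\log N.$$
By \eqref{typeI}, applied for each fixed $n$, the functions $\tau^\sharp$
and $f_\theta$ are bounded by $N^{o(1)}$ on $[N]$, as is $\tau$.

We replace $\tau$ by $\tau^\sharp$ in \eqref{correlation}, one factor at a
time. Each step produces two sums, in which one factor is $\mathcal E$ or
$\tau^\flat$ and the others are $\tau$ or $\tau^\sharp$. As $\psi_i$ takes
each value $O(N^{d-1})$ times on $K\cap\Z^d$, the sum with $\mathcal E$ is
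$O(N^{d-1/4+o(1)})$. In the sum with $\tau^\flat$ we insert
\eqref{separation}. For each $\theta$ we rescale the factors by $N^{o(1)}$
and apply Lemma \ref{neumann} and Proposition \ref{tail}. In view of
\eqref{L1}, this sum is $O(N^{d-\delta})$ for some $\delta=\delta(t)>0$.

It remains to treat $\tau^\sharp$. For $q\leq R$ and $1\leq y\leq N$ we
have $\ell_q(y)=\ell_q(1)+\int_1^N1_{y\geq u}\,du/u$. This is an integral
of the functions $1_{y\geq u}$ against a signed measure of total variation
$O(\log N)$. Apply Lemma \ref{lattice} to the convex sets
$\{x\in K:\psi_i(x)\geq u_i\text{ for all }i\}$ and integrate over
$u_1,\dots,u_t$. We find that
$$\sum_{n\in K\cap\Z^d}\prod_{i=1}^t\tau^\sharp(\psi_i(n))
 =\sum_{q_1,\dots,q_t\leq R}A(\bq)\int_K\prod_{i=1}^t
  \ell_{q_i}(\psi_i(x))\,dx+O(R^{2t}N^{d-1}\log^tN),$$
and $R^{2t}=N^{1/4}$. Finally, if some $q_i$ exceeds $R$, then the
integral over $K$ is
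$$\ll N^d\log^t(N\lcm(\bq))\ll N^dR^{-1/4}\lcm(\bq)^{1/2}.$$
By Lemma \ref{series} the full series converges absolutely, and completing
it costs $O(N^dR^{-1/4})$.
\end{proof}

\begin{proof}[Proof of the Main Theorem from Theorem \ref{power-saving}]
For $1\leq y\leq N$ we have $\ell_q(y)=\log N+O(\log(2qN/y))$. Hence, for
$x\in K$,
$$\prod_{i=1}^t\frac{\ell_{q_i}(\psi_i(x))}{\log N}
 =1+O\Big(\frac1{\log N}\sum_{i=1}^t
  \log^t\frac{2q_iN}{\psi_i(x)}\Big).$$
Moreover
$$\int_K\log^t\frac{2q_iN}{\psi_i(x)}\,dx
 \ll N^{d-1}\int_1^N\log^t\frac{2q_iN}{y}\,dy\ll N^dq_i^{1/2}.$$
Divide the formula of Theorem \ref{power-saving} by $\log^tN$ and apply
both parts of Lemma \ref{series}.
\end{proof}

\section{Degree lowering for Type I sums}\label{lowering-section}

This section contains the main step, which we first describe informally.
Let $f(n)=\sum_{kl=n}\lambda_k$ be a Type I sum, and suppose that for many
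$h$ the function $\Delta_hf$ has a large Fourier coefficient, at $\xi(h)$
say. The variable $l$ is long and carries no weight, so we may restrict it
to the multiples of a typical small prime $p$. What results is a copy of
$f$ dilated by $p$. From this we deduce that $\Delta_mf$ has a large
Fourier coefficient at $p\,\partial_{pm}\xi(h)$ for many $m$, $p$ and $h$,
where $\partial$ denotes an $s$-fold additive difference.

For fixed $m$, Parseval's identity leaves room for only a few such
frequencies. So the equation $p\,\partial_{pm}\xi(h)\approx\theta$ has
many solutions $(p,h)$ for a single $\theta$. Whatever $\xi$ may be,
$\partial_{pm}\xi(h)$ is a sum of $2^s$ functions of $(p,h)$, each constant
in some direction, and differencing in these directions annihilates it.
The function $1/p$ is not annihilated. This forces $\theta$ to be close to
a rational with small denominator. There are few such $\theta$, and a
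frequency that does not depend on $m$ is detected by $U_{s-1}$.

The last of these assertions is part (ii) of the following lemma.

\begin{lemma}[Two Fourier estimates]\label{fourier}
Let $s,M\geq1$ and $f:\Z\to\C$.
\begin{enumerate}
\item[(i)] We have
$U_s(f;M)^4\ll_s M^{-s-3}\sum_{n\in\Z}\sum_{h\in\Z^{s+2}}
 \Delta_hf_{[M]}(n)$.
\item[(ii)] If $|f|\leq1$ on $[M]$, then for every $\theta$
$$M^{-s-1}\sum_{h\in\Z^s}\big|\widehat{\Delta_hf_{[M]}}(\theta)\big|
 \leq2\,U_{s-1}(f;M).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be supported on $[M]$. Then
$$|\widehat g(\theta)|^4
 \leq\Big(\sum_{u\in I_M}\Big|\sum_n\Delta_ug(n)\Big|\Big)^2
 \leq2M\sum_{n,u,u'}\Delta_{u'}\Delta_ug(n).$$
Taking $g=\Delta_hf_{[M]}$ with $h\in I_M^s$ and using H\"older's
inequality, we get (i). Next,
$\widehat{\Delta_ug}(\theta)=\int_0^1\widehat g(x+\theta)
\overline{\widehat g(x)}e(ux)\,dx$. If $|g|\leq1$, then two applications
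of Parseval's identity give
$$\Big(\sum_{u\in I_M}|\widehat{\Delta_ug}(\theta)|\Big)^2
 \leq2M\int_0^1|\widehat g(x+\theta)|^2|\widehat g(x)|^2\,dx
 \leq2M^2\sup|\widehat g|^2.$$
Take square roots, put $g=\Delta_hf_{[M]}$ and sum over $h\in\Z^{s-1}$ to
get (ii).
\end{proof}

\begin{proposition}[Degree lowering]\label{lowering}
Let $s\geq1$, and put $r=2^s$ and $C=2^{r+4}$. Let $D\geq1$, $P\geq2$ and
$N\geq DP^C$ be integers. Suppose that
$$f(n)=\sum_{k\leq D}\lambda_k1_{k|n},\qquad
 \sum_{k\leq D}\frac{|\lambda_k|}k\leq1,$$
and that $|f|\leq1$ on $[N]$. Then there is an integer $M$ with
$N/(4P)\leq M\leq N$ and
$$U_s(f;N)^r\ll_s P^{-1/C}+P^C\,U_{s-1}(f;M).$$
\end{proposition}

\stsubsection{Proof of Proposition \ref{lowering}}
Implied constants now depend on $s$ only. Put $\eps=P^{-1/C}$. By
Chebyshev's estimate and the pigeonhole principle, there is a set $\cP$ of
primes in $(P,2P]$ that lies in an interval of length $\eps P$ and
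satisfies
$$|\cP|\gg\eps P/\log P\gg\eps^2P.$$
Let $M=\lfloor N/\max\cP\rfloor$. Then $M\geq N/(4P)$, and
\begin{equation}\label{pM}
 0\leq N-pM\leq\eps N+2P\ll\eps N\qquad(p\in\cP).
\end{equation}

For each $h\in\Z^s$ choose $\xi(h)\in\R$ and $z(h)\in\C$, with
$|z(h)|\leq1$ and with $z(h)=0$ for $h\notin I_N^s$, such that
$$z(h)\,\widehat{\Delta_hf_{[N]}}(\xi(h))
 =\sup_\theta\big|\widehat{\Delta_hf_{[N]}}(\theta)\big|.$$
Define the dual function
$$F(x):=N^{-s}\sum_{h\in\Z^s}z(h)e(\xi(h)x)
 \prod_{\omega\in\{0,1\}^s\setminus\{0\}}
 \mathcal C^{|\omega|}f_{[N]}(x+\omega\cdot h).$$
Then $|F|\leq2^s$ and
\begin{equation}\label{duality}
 U_s(f;N)=\E_{n\in[N]}f(n)F(n).
\end{equation}
For $m\in\Z^s$ write $\omega m:=(\omega_1m_1,\dots,\omega_sm_s)$ and
$$\partial_m\xi(h):=\sum_{\omega\in\{0,1\}^s}(-1)^{|\omega|}
 \xi(h-\omega m).$$

The first claim bounds correlations of $F$ along the multiples of $q$. It
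matters that there is no loss in $q$, and that $g$ need not be bounded.

\begin{claim}\label{interchange}
Let $q,Y$ be positive integers with $qY\leq N$, and let $g:\Z\to\C$. Then
$$\big|\E_{n\in[Y]}g(n)F(qn)\big|^r
 \ll Y^{-s-1}\sum_{m\in I_Y^s}\E_{h\in I_N^s}
 \big|\widehat{\Delta_mg_{[Y]}}\big(q\,\partial_{qm}\xi(h)\big)\big|
 \leq U_s(g;Y).$$
\end{claim}

\begin{proof}
Insert the definition of $F$ to obtain a sum over
$(n,h)\in\Z\times\Z^s$. Let $v_j=(1,-q\mathbf e_j)$, where $\mathbf e_j$ is
the $j$th unit vector of $\Z^s$. The factor
$\mathcal C^{|\omega|}f_{[N]}(qn+\omega\cdot h)$ is invariant under
translation by $v_j$ whenever $\omega_j=1$. So the product over
$\omega\neq0$ has the form $u_1\cdots u_s$ required in Lemma \ref{cs}. We
apply that lemma with $H=Y$, with
$$G(n,h)=g_{[Y]}(n)z(h)e(qn\xi(h)),$$
and with $X=I_Y\times I_{2N}^s$, which has size $\asymp YN^s$. We have
$$\Delta_{m_1v_1}\cdots\Delta_{m_sv_s}G(n,h)
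 =z'(h,m)\,\Delta_mg_{[Y]}(n)\,e\big(qn\,\partial_{qm}\xi(h)\big),$$
where $z'(h,m)$ is independent of $n$ and $|z'(h,m)|\leq|z(h)|$. Summing
over $n$ first gives the first inequality. The second is immediate from
the definition of $U_s$.
\end{proof}

The next step is the only one that uses the Type I structure of $f$.

\begin{claim}\label{dilation}
We have $U_s(f;N)=\E_{p\in\cP}\E_{n\in[M]}f(n)F(pn)+O(\eps)$.
\end{claim}

\begin{proof}
Let $w(l):=\E_{p\in\cP}(p1_{p|l}-1)=\E_{p\in\cP}\,p\,\tilde c_p(l)$.
Expanding $f$ gives the identity
\begin{equation}\label{insertion}
 \E_{p\in\cP}\,p\sum_{n\leq N/p}f(n)F(pn)-\sum_{n\leq N}f(n)F(n)
 =\sum_{k\leq D}\lambda_k\sum_{l\leq N/k}w(l)F(kl).
\end{equation}
By \eqref{pM} and \eqref{duality}, and since $f$ and $F$ are bounded, it
suffices to show that the right hand side is $O(\eps N)$.

Fix $k\leq D$ and let $Y=\lfloor N/k\rfloor\geq P^C$. Lemma
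\ref{fourier}(i) bounds $U_s(w;Y)^4$ in terms of the correlation of the
real function $w$ along the $4r$ forms $n+\omega\cdot h$,
$\omega\in\{0,1\}^{s+2}$. This correlation is taken over the convex subset
of $[-Y,Y]^{s+3}$ on which all these forms lie in $[1,Y]$. The forms make
up a system of finite complexity and size $1$. Lemmas \ref{lattice} and
\ref{series}, applied to this system, yield
\begin{align*}
 U_s(w;Y)^4
 &\ll\Big(\frac{2P}{|\cP|}\Big)^{4r}\sum_{\bq\in\cP^{4r}}
   \Big(|A(\bq)|+\frac{\lcm(\bq)}Y\Big)\\
 &\ll\eps^{-8r}\big(P^{-1/2}+P^{8r-C}\big)\ll\eps^{4r}.
\end{align*}
Here we used that $\lcm(\bq)>P$ in every term, that $P=\eps^{-C}$, and
that $C\geq32r$. By Claim \ref{interchange} with $q=k$ and $g=w$, the sum
over $l$ in \eqref{insertion} is therefore $O(\eps N/k)$. The claim
follows because $\sum_k|\lambda_k|/k\leq1$.
\end{proof}

We combine Claim \ref{dilation} with H\"older's inequality and with Claim
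\ref{interchange}, this time for $q=p$, $Y=M$ and $g=f$. The result is
$$U_s(f;N)^r\ll\eps+M^{-s-1}\sum_{m\in I_M^s}\E_{p\in\cP}\E_{h\in I_N^s}
 \big|\widehat{\Delta_mf_{[M]}}\big(p\,\partial_{pm}\xi(h)\big)\big|.$$
To discretise the frequencies, let $T=\lceil M/\eps\rceil$ and
$\Theta=\{a/T:0\leq a<T\}$. For $\theta\in\Theta$, let $\rho_m(\theta)$ be
the proportion of pairs $(p,h)\in\cP\times I_N^s$ for which
\begin{equation}\label{level-set}
 p\,\partial_{pm}\xi(h)\in[\theta,\theta+1/T)+\Z.
\end{equation}
Thus $\sum_\theta\rho_m(\theta)=1$. The derivative of
$\widehat{\Delta_mf_{[M]}}$ is $O(M^2)$, so moving its argument by at most
$1/T$ changes it by $O(\eps M)$. Hence
\begin{equation}\label{discrete}
 U_s(f;N)^r\ll\eps+M^{-s-1}\sum_{m\in I_M^s}\sum_{\theta\in\Theta}
 \rho_m(\theta)\big|\widehat{\Delta_mf_{[M]}}(\theta)\big|.
\end{equation}

Let $Q=(4P)^{2^r}$. Call $\theta\in\Theta$ \emph{major} if
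$\|q\theta\|\leq Q/T$ for some $q\in[Q]$, and \emph{minor} otherwise.

\begin{claim}\label{reciprocals}
If $\theta$ is minor, then $\rho_m(\theta)\ll\eps^3$ for every
$m\in I_M^s$.
\end{claim}

\begin{proof}
Let $E\subseteq\cP\times I_N^s$ be the set of solutions of
\eqref{level-set}. Consider the $r$ vectors $v_\omega=(1,\omega m)$,
$\omega\in\{0,1\}^s$. We first show that $E$ contains no parallelepiped
\begin{equation}\label{box}
 (p_S,h_S)=(p,h)+\sum_{\omega\in S}y_\omega v_\omega
 \qquad(S\subseteq\{0,1\}^s)
\end{equation}
in which all the integers $y_\omega$ are non-zero.

Suppose that it does. After choosing another vertex as base point, we may
assume that all $y_\omega$ are positive. The point $h_S-p_S\,\omega m$
does not change when $\omega$ is added to or removed from $S$. Therefore
\begin{equation}\label{cancellation}
 \sum_S(-1)^{|S|}\partial_{p_Sm}\xi(h_S)
 =\sum_\omega(-1)^{|\omega|}\sum_S(-1)^{|S|}\xi(h_S-p_S\,\omega m)=0.
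\end{equation}
By \eqref{level-set}, each of the $2^r$ numbers
$\theta-p_S\,\partial_{p_Sm}\xi(h_S)$ is within $1/T$ of an integer.
Multiply it by the integer $(-1)^{|S|}\Pi/p_S$, where $\Pi:=\prod_Sp_S$,
and sum over $S$. The terms involving $\xi$ cancel by
\eqref{cancellation}, and we are left with
$$\|q\theta\|\leq\frac{2^r\Pi}T\leq\frac QT,\qquad\text{where}\quad
 q:=\sum_S(-1)^{|S|}\frac{\Pi}{p_S}\in\Z.$$
Since $1/p_S=\int_0^1x^{p_S-1}\,dx$, we have
$$q=\Pi\int_0^1x^{p-1}\prod_\omega(1-x^{y_\omega})\,dx,$$
so that $0<q\leq\Pi\leq Q$. Thus $\theta$ is major, a contradiction.

Now apply Lemma \ref{cs} to the $r$ vectors $v_\omega$, with $G=1_E$, all
$u_\omega=1$, $H=P$ and $X=[2P]\times I_{2N}^s$. This choice of $X$ is
admissible because $PM\leq N$. The right hand side of the lemma counts
parallelepipeds \eqref{box} in $E$. Only the $O(P^{r-1})$ tuples
$(y_\omega)$ with a zero entry contribute, and so
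$(|E|/|X|)^{2^r}\ll1/P$. It follows that
$$\eps^2\rho_m(\theta)\ll|E|/|X|\ll P^{-1/2^r}=\eps^{16},$$
which is more than was claimed.
\end{proof}

We can now estimate \eqref{discrete}. For each $m$, the Cauchy--Schwarz
inequality, Claim \ref{reciprocals} and Parseval's identity on $\Z/T\Z$
give
$$\sum_{\theta\text{ minor}}\rho_m(\theta)
 \big|\widehat{\Delta_mf_{[M]}}(\theta)\big|
 \leq\Big(\sum_{\theta\text{ minor}}\rho_m(\theta)^2\Big)^{1/2}(TM)^{1/2}
 \ll(\eps^3TM)^{1/2}\ll\eps M.$$
So the minor $\theta$ contribute $O(\eps)$ to \eqref{discrete}.

If $a/T$ is major, then for some $q\in[Q]$ the residue of $qa$ modulo $T$
is one of at most $2Q+1$ values. Each of these arises from at most $q$
values of $a$. Hence there are at most $3Q^3\ll P^C$ major $\theta$. By
Lemma \ref{fourier}(ii) and the bound $\rho_m(\theta)\leq1$, each of them
contributes at most $2\,U_{s-1}(f;M)$ to \eqref{discrete}. This proves
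Proposition \ref{lowering}.\qed

\section{Uniformity of Ramanujan sums with large moduli}
\label{final-section}

It remains to prove Proposition \ref{tail}. We treat the case $s=0$
directly and then apply degree lowering repeatedly. Implied constants may
depend on $s$ and $\eta$.

\begin{proof}[Proof of Proposition \ref{tail}]
By \eqref{typeI} and the divisor bound, there is $Z$ with
$1\leq Z\leq N^{o(1)}$ such that $g:=f/Z$ is bounded by $1$ on $[N]$ and
has the form $\sum_{k\leq\sqrt N}\lambda_k1_{k|n}$ with
$\sum_k|\lambda_k|/k\leq1$. Since $U_s(f;N)=Z^{2^s}U_s(g;N)$, it is enough
to find $\delta_s\in(0,1/4]$, depending only on $s$ and $\eta$, such that
\begin{equation}\label{induction}
 U_s(g;M)\ll N^{-\delta_s}\qquad
 \text{for all integers }M\in[N^{1-\delta_s},N].
\end{equation}
As $U_s(g;M)\leq2^s$, we may assume that $N$ is large.

Let $s=0$. The reduced fractions $a/q$ with $q\leq\sqrt N$ are
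$1/N$-separated modulo $1$. Opening the Ramanujan sums and summing the
geometric series, we therefore get
$$\big|\widehat{g_{[M]}}(\theta)\big|
 \leq N^{-\eta}\sum_{q\leq\sqrt N}\ \sum_{a\in(\Z/q\Z)^*}
 \min\big(N,\|\theta+a/q\|^{-1}\big)\ll N^{1-\eta}\log N$$
for all $\theta$ and all $M\leq N$. Thus \eqref{induction} holds with
$\delta_0=\eta/3$.

Now let $s\geq1$, and suppose that $\delta_{s-1}$ has been found. With $C$
as in Proposition \ref{lowering}, put
$$\sigma=\frac{\delta_{s-1}}{2C},\qquad P=\lfloor N^\sigma\rfloor,\qquad
 \delta_s=\frac{\sigma}{2^sC}.$$
If $N^{1-\delta_s}\leq M\leq N$, then $\sqrt NP^C\leq N^{5/8}\leq M$. So
Proposition \ref{lowering} applies to $g$, with
$D=\lfloor\sqrt N\rfloor$ and with $M$ in place of $N$. It provides an
integer $M'\leq N$ with
$M'\geq N^{1-2\sigma}/4\geq N^{1-\delta_{s-1}}$ and
$$U_s(g;M)^{2^s}\ll P^{-1/C}+P^C\,U_{s-1}(g;M')
 \ll N^{-\sigma/C}+N^{-\delta_{s-1}/2}\ll N^{-2^s\delta_s}.$$
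This is \eqref{induction}.
\end{proof}

By the reductions of Section \ref{reduction-section}, Theorem
\ref{power-saving} and the Main Theorem are now proved.

\begin{thebibliography}{99}

\bibitem{browning} T.~D.~Browning,
\emph{The divisor problem for binary cubic forms,}
J. Th\'eor. Nombres Bordeaux {\bf 23} (2011), 579--602.

\bibitem{daboussi} H.~Daboussi,
\emph{Fonctions multiplicatives presque p\'eriodiques B,}
Ast\'erisque {\bf 24--25} (1975), 321--324.

\bibitem{fh} N.~Frantzikinakis and B.~Host,
\emph{Higher order Fourier analysis of multiplicative functions and
applications,}
J. Amer. Math. Soc. {\bf 30} (2017), 67--157.

\bibitem{gowers} W.~T.~Gowers,
\emph{A new proof of Szemer\'edi's theorem,}
Geom. Funct. Anal. {\bf 11} (2001), 465--588.

\bibitem{gt-linear} B.~Green and T.~Tao,
\emph{Linear equations in primes,}
Ann. of Math. {\bf 171} (2010), 1753--1850.

\bibitem{gt-mobius} B.~Green and T.~Tao,
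\emph{The M\"obius function is strongly orthogonal to nilsequences,}
Ann. of Math. {\bf 175} (2012), 541--566.

\bibitem{gt-orbits} B.~Green and T.~Tao,
\emph{The quantitative behaviour of polynomial orbits on nilmanifolds,}
Ann. of Math. {\bf 175} (2012), 465--540.

\bibitem{gtz} B.~Green, T.~Tao and T.~Ziegler,
\emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm,}
Ann. of Math. {\bf 176} (2012), 1231--1372.

\bibitem{grimmelt} L.~Grimmelt and J.~Ter\"av\"ainen,
\emph{Random linear configurations in dense sets and primes,}
arXiv:2607.28091.

\bibitem{katai} I.~K\'atai,
\emph{A remark on a theorem of H.~Daboussi,}
Acta Math. Hungar. {\bf 47} (1986), 223--225.

\bibitem{leng} J.~Leng,
\emph{Efficient equidistribution of nilsequences,}
arXiv:2312.10772.

\bibitem{lss} J.~Leng, A.~Sah and M.~Sawhney,
\emph{Quasipolynomial bounds on the inverse theorem for the Gowers
$U^{s+1}[N]$-norm,}
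arXiv:2402.17995.

\bibitem{mstt} K.~Matom\"aki, X.~Shao, T.~Tao and J.~Ter\"av\"ainen,
\emph{Higher uniformity of arithmetic functions in short intervals I.
All intervals,}
Forum Math. Pi {\bf 11} (2023), e29.

\bibitem{matthiesen} L.~Matthiesen,
\emph{Correlations of the divisor function,}
Proc. London Math. Soc. {\bf 104} (2012), 827--858; arXiv:1011.0019.

\bibitem{matthiesen-mult} L.~Matthiesen,
\emph{Linear correlations of multiplicative functions,}
Proc. London Math. Soc. {\bf 121} (2020), 372--425; arXiv:1606.04482.

\bibitem{peluse} S.~Peluse,
\emph{On the polynomial Szemer\'edi theorem in finite fields,}
Duke Math. J. {\bf 168} (2019), 749--774.

\bibitem{pp} S.~Peluse and S.~Prendiville,
\emph{Quantitative bounds in the nonlinear Roth theorem,}
arXiv:1903.02592.

\bibitem{ramanujan} S.~Ramanujan,
\emph{On certain trigonometrical sums and their applications in the theory
of numbers,}
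Trans. Cambridge Philos. Soc. {\bf 22} (1918), 259--276.

\bibitem{teravainen} J.~Ter\"av\"ainen,
\emph{Quantitative Gowers uniformity of the primes in intervals of length
$X^{5/8+\varepsilon}$,}
arXiv:2610.03707.

\end{thebibliography}
\end{document}
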